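\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[right=3cm, left=3cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\spl}{\mathfrak{sp}}
\newcommand{\cH}{\widehat{H}}
\newcommand{\rH}{\widetilde{H}}

\begin{document}
\title[Mod $p$ cohomology of level mapping class groups]{A splitting for
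the mod $p$ cohomology of level mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In a stable range, the rational cohomology of the level $L$ mapping class
group $\Mod_g(L)$ does not depend on $L$. We describe how its mod $p$
cohomology depends on the power of $p$ dividing $L$. Let $g\geq 2k+2$. Once
that power exceeds an explicit bound, independent of $g$, the cohomology ring
in degrees at most $k$ is the tensor product of an exterior algebra on
$2g^2+g$ generators with a finite algebra that no longer changes. In these
degrees the mod $p$ Betti numbers of the moduli spaces of curves with level
$p^m$ structure are therefore eventually constant, and the order of the
torsion in their integral homology is bounded by a power of the level.
\end{abstract}
\maketitle

\section*{Introduction}

Let $\Mod_g$ be the mapping class group of a closed oriented surface
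$\Sigma_g$. Its level $L$ subgroup $\Mod_g(L)$ is the kernel of the action on
$H_1(\Sigma_g;\Z/L)$. For $L\geq 3$ this is the fundamental group of an
aspherical manifold, the moduli space of curves with a full level $L$
structure. Putman \cite{putman-level} proved that $H^k(\Mod_g(L);\Q)$ is
independent of $L$ when $g$ exceeds a quadratic function of $k$. At primes
dividing the level much less is known. The first homology group is described
by work of Sato \cite{sato} and Putman \cite{putman-picard}, and it has a
large amount of torsion. For fixed $L$ and growing $g$, Putman and Sam
\cite{ps} prove a finite generation theorem for the mapping class groups of
surfaces with one boundary component.

A basic problem is to understand what happens when the genus is fixed and the
level runs through the powers of $p$. Are the mod $p$ Betti numbers bounded
in a stable range? Does the cohomology ring stabilize? The general theory of
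$p$-adic analytic towers \cite{blls} allows growth by a positive power of the
index. For $\SL_n(\Z)$ there is a precise picture. Calegari and Emerton
\cite{ce} show that the completed homology is finitely generated over $\Z_p$
in a stable range. Calegari \cite{calegari} proposes that the mod $p$
cohomology at level $p^m$ is the tensor product of the completed cohomology
with an exterior algebra, and Randal-Williams \cite{rw} proves this in degrees
less than $p-1$. For mapping class groups, both questions have to our knowledge
been open in every degree $k\geq 2$. We answer them affirmatively, and we prove
the analogue of Calegari's formula at all sufficiently deep levels.

One input is recent. Gaifullin \cite{gaifullin} proved that the homology of
the Torelli group is finitely generated in a stable range. His first step is
to deduce from a theorem of Minahan \cite{minahan} that transvections act
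unipotently on this homology. We use that step and recall its proof. It does
not by itself control $\Mod_g(p^m)$, because the homology of the congruence
subgroups of $\Sp_{2g}(\Z)$, with twisted coefficients, enters as well.

\subsection*{Content}

In Section \ref{sec:basic} we fix notation, formulate Gaifullin's argument
for several commuting elements at once, and recall the case of the Torelli
group.

In Section \ref{sec:complex} we introduce a complex of coloured isotropic
vectors and prove that it is highly acyclic. It resembles the complexes used
for congruence subgroups of general linear groups in
\cite{charney,putman-cong,cefn}. We allow denominators prime to the level,
and this makes a short direct proof possible.

In Section \ref{sec:unipotence} we prove a unipotence theorem that is uniform
in the level and in the genus (Theorem \ref{thm:unipotent}). For $g\geq 2k+2$
and every $L$, each transvection $t$ satisfies
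\[
(t-1)^{(k+2)^4}\,H_k(\Mod_g(L);\Z)=0 .
\]

Section \ref{sec:splitting} contains the main result. Fix $D$ prime to $p$,
and let $\cH^*$ be the colimit over $m$ of the rings $H^*(\Mod_g(Dp^m);\F_p)$.
Suppose that
\[
g\geq 2k+2 \qquad\text{and}\qquad
m\geq \lceil 4\log_p(k+2)\rceil+\lceil\log_2(k+1)\rceil+1 .
\]
We show in Theorem \ref{thm:main} that in degrees at most $k$ the ring $\cH^*$
is finite, and that there is a canonical, equivariant and multiplicative
isomorphism
\[
H^*(\Mod_g(Dp^m);\F_p)\;\cong\;
\Lambda^*\bigl(\spl_{2g}(\F_p)^\vee\bigr)\otimes_{\F_p}\cH^* .
\]

In Section \ref{sec:appl} we derive consequences for Betti numbers
(\ref{subsec:betti}) and for the growth of integral torsion
(\ref{subsec:torsion}). We do not compute the finite ring $\cH^*$ beyond
degree one, and we do not prove the splitting below the stated bound on $m$.
These problems are discussed in \ref{subsec:open}.

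\section{Level subgroups: basic features}\label{sec:basic}

Throughout, $g\geq 2$. Let $H=H_1(\Sigma_g;\Z)$, with intersection form
$\omega$ and symplectic basis $e_1,\dots,e_g,f_1,\dots,f_g$. We write $\Sp$
for $\Sp_{2g}(\Z)$ and $\Sp(L)$ for the kernel of the surjection
$\Sp\to\Sp_{2g}(\Z/L)$. The map $\Mod_g\to\Sp$ is onto, and its kernel is the
Torelli group $\I_g$. So there is an exact sequence
\begin{equation}\label{eq:extension}
1\longrightarrow \I_g\longrightarrow \Mod_g(L)\longrightarrow \Sp(L)
\longrightarrow 1 .
\end{equation}

For any $y\in H$, primitive or not, the \emph{transvection} $t_y\in\Sp$ is
given by
\[
t_y(v)=v+\omega(y,v)\,y .
\]
We have $\gamma t_y\gamma^{-1}=t_{\gamma y}$ for $\gamma\in\Sp$, and
$t_{sy}=t_y^{s^2}$ for $s\in\Z$. The class of $t_y$ modulo $\Sp(L)$ depends
only on $y$ modulo $L$. The group $\Sp$ is generated by transvections and acts
transitively on primitive vectors. With a suitable convention on handedness,
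the Dehn twist $T_a$ about a curve $a$ maps to $t_{[a]}$. See
\cite[Chapter 6]{fm} for these facts.

\begin{defn}
An $\Sp$-module $M$ is \emph{$n$-unipotent} if $(t_y-1)^nM=0$ for all
$y\in H$.
\end{defn}

By the formulas above it suffices to check this for one primitive $y$. The
property passes to subquotients. An extension of an $n$-unipotent module by an
$n'$-unipotent module is $(n+n')$-unipotent.

If $\Gamma$ is a normal subgroup of a group $E$ and $M$ is an $E$-module, then
$E/\Gamma$ acts on $H_*(\Gamma;M)$ \cite[III.8]{brown}. The next lemma, for one
element and trivial coefficients, is the argument of \cite{gaifullin}. Reduced
homology is written $\rH_*$, and $\rH_{-1}(X)=0$ means that $X$ is not empty.

\begin{lem}\label{lem:centralizer}
Let $\Gamma$, $E$ and $M$ be as above, and let $\tau_1,\dots,\tau_N$ be
commuting elements of $E/\Gamma$. Let $E$ act on a simplicial complex $X$ with
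$\rH_d(X;\Z)=0$ for $d<k$. For a simplex $\sigma$, let $\Gamma_\sigma$ be the
subgroup of $\Gamma$ fixing all its vertices. Assume that for every $\sigma$
there are an index $i$ and a lift $\tau\in E$ of $\tau_i$ such that
\begin{enumerate}
\item $\tau$ fixes all vertices of $\sigma$,
\item $\tau$ centralizes $\Gamma_\sigma$, and
\item $(\tau-1)^nM=0$.
\end{enumerate}
Then $\prod_{i=1}^N(\tau_i-1)^{n(k+1)}$ annihilates $H_k(\Gamma;M)$.
\end{lem}

\begin{proof}
Let $C_*$ be the complex of ordered simplicial chains on $X$. It consists of
permutation modules for $E$. The kernel of the augmentation $C_*\to\Z$ is a
complex of free abelian groups without homology in degrees less than $k$.
Hence the map on hyperhomology
\[
H_k(\Gamma;C_*\otimes M)\longrightarrow H_k(\Gamma;M)
\]
is onto. It is $E/\Gamma$-equivariant, as is the spectral sequence
\[
E^1_{s,j}=H_j(\Gamma;C_s\otimes M)\Longrightarrow
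H_{s+j}(\Gamma;C_*\otimes M).
\]

By Shapiro's lemma, $E^1_{s,j}$ is the direct sum of the groups
$H_j(\Gamma_\sigma;M)$, where $\sigma$ runs through representatives of the
$\Gamma$-orbits of ordered $s$-simplices. Choose $i$ and $\tau$ for $\sigma$.
By (1), $\tau_i$ preserves the summand belonging to $\sigma$. By (2), it acts
there through the $\Gamma_\sigma$-linear automorphism $\tau$ of $M$. By (3),
the summand is annihilated by $(\tau_i-1)^n$.

Since the $\tau_i$ commute, $\Pi=\prod_i(\tau_i-1)^n$ annihilates every
summand, and thus the whole $E^1$-page. At most $k+1$ terms contribute to
total degree $k$. So $\Pi^{k+1}$ annihilates $H_k(\Gamma;C_*\otimes M)$ and its
quotient $H_k(\Gamma;M)$.
\end{proof}

For a primitive $x\in H$, the \emph{complex of homologous curves} $\C_x$ has as
its vertices the isotopy classes of oriented simple closed curves representing
$x$. A set of vertices is a simplex if the curves can be realized disjointly.

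\begin{thm}[Minahan \cite{minahan}]\label{thm:minahan}
We have $\rH_d(\C_x;\Z)=0$ for $d\leq g-3$.
\end{thm}

\begin{cor}[Gaifullin \cite{gaifullin}]\label{cor:torelli}
Let $R$ be an abelian group and let $j\leq g-2$. Then the $\Sp$-module
$H_j(\I_g;R)$ is $(j+1)$-unipotent.
\end{cor}

\begin{proof}
Let $x$ be primitive and let $E\subset\Mod_g$ be the preimage of the group
generated by $t_x$. It acts on $\C_x$. If $a$ is a vertex of a simplex
$\sigma$, then $T_a$ lifts $t_x$, fixes all vertices of $\sigma$, and commutes
with every mapping class that fixes $a$. Apply Lemma \ref{lem:centralizer} with
$\Gamma=\I_g$, $M=R$ and $N=n=1$.
\end{proof}

\section{A complex of coloured isotropic vectors}\label{sec:complex}

The argument for $\I_g$ cannot be repeated verbatim for $\Sp(L)$. For odd
$L>1$ the group $H_1(\Sp(L);\Z)$ maps onto $\mathrm{Sym}^2(H/L)$, on which
$(t_{e_1}-1)^2$ is not zero. We will use several commuting transvections
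simultaneously.

Fix $L\geq 2$. Let $A$ be the ring of rational numbers with denominators prime
to $L$, and put $I=LA$. This ideal lies in the Jacobson radical of $A$. Write
$H_A=H\otimes A$.

\begin{defn}
For $1\leq N\leq g$, the simplicial complex $X_N$ has as its vertices the pairs
$(i,y)$ with $1\leq i\leq N$ and $y\in e_i+IH_A$. We call $i$ the
\emph{colour} of the vertex. A set of vertices is a simplex if the colours are
distinct and the vectors are pairwise orthogonal.
\end{defn}

We start with a standard combinatorial fact. Let $S$ be a finite ordered set,
and let $\G$ be a collection of subsets of $S$, each with one or two elements.
A subset $T\subset S$ is a \emph{cover} if it meets every member of $\G$. Let
$P(S,\G)$ be the chain complex with the covers as a basis, where $T$ has degree
$|T|$. Its differential is the simplicial one, with those faces omitted that
are not covers. Up to isomorphism it does not depend on the order of $S$.

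\begin{lem}\label{lem:covers}
We have $H_d(P(S,\G))=0$ for $d<|S|/2$.
\end{lem}

\begin{proof}
We use induction on $|S|$, the case $S=\emptyset$ being vacuous. Pick $v\in S$.
If $v$ lies in no member of $\G$, then $P(S,\G)$ is the cone of an identity map
and is acyclic. So assume that $v$ lies in some member. Let $P'$ be the
subcomplex spanned by the covers that do not contain $v$, and let $P''$ be the
quotient.

The complex $P''$ is $P(S\setminus\{v\},\G'')$ shifted up by one, where $\G''$
consists of the members not containing $v$. By induction its homology lies in
degrees at least $1+(|S|-1)/2$.

If $\{v\}\in\G$, then $P'=0$. Otherwise the set $W$ of all $w$ with
$\{v,w\}\in\G$ is not empty, and every cover avoiding $v$ contains $W$. Then
$P'$ is $P(S\setminus(W\cup\{v\}),\G')$ shifted up by $|W|$, where $\G'$
consists of the members disjoint from $W\cup\{v\}$. By induction its homology
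lies in degrees at least
\[
|W|+\frac{|S|-|W|-1}{2}\geq\frac{|S|}{2}.
\]
The long exact sequence finishes the proof.
\end{proof}

Next we treat a linear version of $X_N$. For a nonempty set
$S\subset\{1,\dots,g\}$, let $Z_S$ be the complex with vertices $(i,z)$, where
$i\in S$ and $z\in I^{\oplus g}$. A set of vertices is a simplex if any two of
its members $(i,z)$ and $(j,z')$ satisfy $i\neq j$ and $z_j=z'_i$.

\begin{lem}\label{lem:linear}
We have $\rH_d(Z_S;\Z)=0$ for $d+1<|S|/2$.
\end{lem}

\begin{proof}
For $T\subset S$, let $\E(T)$ be the set of those subsets of $\{1,\dots,g\}$
which have one or two elements and meet $T$. A simplex with colour set $T$ is
the same as a function $\E(T)\to I$: its vertex $(i,z)$ assigns the value $z_j$
to $\{i,j\}$. Faces are obtained by restricting functions. The augmented chain
complex of $Z_S$ is therefore
\[
\bigoplus_{T\subset S}\Z[I]^{\otimes\E(T)},
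\]
with the summand for $T$ in degree $|T|-1$. A face map applies the augmentation
$\Z[I]\to\Z$ to each factor that it forgets.

Write $\Z[I]=\Z\cdot[0]\oplus J$, where the free abelian group $J$ is the
kernel of the augmentation. Expand the tensor products, and sort the terms by
the set $\mathcal F\subset\E(S)$ of positions at which the factor is $J$. Such
a term occurs for $T$ exactly when $T$ meets every member of $\mathcal F$. The
face maps are the identity between the terms for $\mathcal F$ where both occur,
and they are zero otherwise. Hence the augmented chain complex, shifted up by
one, is
\[
\bigoplus_{\mathcal F\subset\E(S)}J^{\otimes\mathcal F}\otimes
P\bigl(S,\{\epsilon\cap S:\epsilon\in\mathcal F\}\bigr).
\]
Now apply Lemma \ref{lem:covers}.
\end{proof}

We pass from the linear version to $X_N$ by a poset fibre argument in the style
of Quillen \cite{quillen}.

\begin{thm}\label{thm:acyclic}
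We have $\rH_d(X_N;\Z)=0$ for $d+1<N/2$.
\end{thm}

\begin{proof}
Write a vector of $H_A$ as a pair $(b,a)\in A^g\times A^g$ of its $e$- and
$f$-coordinates, so that
\[
\omega\bigl((b,a),(b',a')\bigr)=b\cdot a'-a\cdot b'.
\]
A vertex of colour $i$ is given by an element $b$ of $B_i=e_i+I^{\oplus g}$ and
an element $a$ of $I^{\oplus g}$. Let $Y$ be the join of the discrete sets
$B_1,\dots,B_N$. Forgetting $a$ defines a simplicial map $X_N\to Y$.

Let $\beta=(b_i)_{i\in S}$ be a simplex of $Y$, and let $X_\beta$ be the
preimage of the closed simplex $\beta$. Put $b_j=e_j$ for
$j\in\{1,\dots,g\}\setminus S$. The matrix with rows $b_1,\dots,b_g$ is
congruent to the identity modulo $I$, so it is invertible over $A$. Hence
\[
a\longmapsto z=(a\cdot b_1,\dots,a\cdot b_g)
\]
is a bijection of $I^{\oplus g}$. In these coordinates, two vertices $(i,z)$
and $(j,z')$ of $X_\beta$ with $i\neq j$ are orthogonal exactly when
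$z_j=z'_i$. Thus $X_\beta\cong Z_S$.

Let $\mathcal P$ and $\mathcal Q$ be the posets of simplices of $X_N$ and $Y$.
Order $\mathcal R=\mathcal P\sqcup\mathcal Q$ by declaring in addition that
$\sigma<\beta$ if $\sigma$ lies in $X_\beta$. Then $\mathcal R$ deformation
retracts onto $\mathcal Q$. Build $\mathcal R$ from $\mathcal P$ by adding the
elements of $\mathcal Q$ in order of decreasing dimension. Elements of equal
dimension are incomparable. Adding $\beta=(b_i)_{i\in S}$ cones off its link,
which is homeomorphic to the join of $X_\beta$ with the sets $B_j$ for
$j\in\{1,\dots,N\}\setminus S$.

The join of these $N-|S|$ nonempty sets has free reduced homology, concentrated
in degree $N-|S|-1$. By Lemma \ref{lem:linear}, the link therefore has no
reduced homology in degree $d$ if
\[
d+1<\frac{|S|}{2}+N-|S| .
\]
The right hand side is at least $N/2$. It follows that
$H_{d+1}(\mathcal R,\mathcal P)=0$ for $d+1<N/2$. In this range
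$\rH_d(\mathcal R)=\rH_d(Y)$ vanishes too, and so does $\rH_d(\mathcal P)$.
\end{proof}

\section{Unipotence at every level}\label{sec:unipotence}

\begin{prop}\label{prop:product}
Let $L\geq 2$, let $M$ be an $n$-unipotent $\Sp$-module, and let
$N=2k+1\leq g$. Then
\[
\prod_{i=1}^{N}(t_{e_i}-1)^{n(k+1)}
\]
annihilates $H_k(\Sp(L);M)$.
\end{prop}

\begin{proof}
Let $E$ be the group generated by $\Gamma=\Sp(L)$ and the commuting elements
$t_{e_1},\dots,t_{e_N}$. It fixes each $e_i$ modulo $L$, so it acts on $X_N$.
By Theorem \ref{thm:acyclic} we have $\rH_d(X_N;\Z)=0$ for $d<k$.

Let $\sigma$ be a simplex and let $(i,y)$ be one of its vertices. The
denominators of $y$ are prime to $L$, so there is an integer $s\equiv1\bmod L$
with $sy\in H$. Then $sy\equiv e_i\bmod LH$, and hence $\tau=t_{sy}$ lies in
$t_{e_i}\Gamma$. All vectors of $\sigma$ are orthogonal to $y$, so $\tau$ fixes
them. Every element of $\Gamma_\sigma$ fixes $sy$, and so commutes with $\tau$.
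Finally, $(\tau-1)^nM=0$ by assumption. The claim now follows from Lemma
\ref{lem:centralizer}.
\end{proof}

We convert this product of different transvections into a power of a single
one.

\begin{lem}\label{lem:polarize}
Let $g\geq N+1$, and let $V$ be an $\Sp$-module annihilated by
$\prod_{i=1}^N(t_{e_i}-1)^r$. Then $V$ is $6rN$-unipotent.
\end{lem}

\begin{proof}
Let $U\subset H$ be the span of $e_1,\dots,e_g$. Call a tuple in $U$
\emph{basic} if it extends to a basis of $U$. The transvections $t_w$ with
$w\in U$ commute, and we work in the group ring of the abelian group that they
generate.

For $w,w'\in U$ the endomorphisms $t_w-1$ and $t_{w'}-1$ of $H$ have product
zero, and $t_w-1$ is a quadratic function of $w$. This gives the identity
\[
t_y=t_{y+u}\,t_{y+v}\,t_{u+v}\,t_{y+u+v}^{-1}\,t_u^{-1}\,t_v^{-1}
\qquad (y,u,v\in U)
\]
in $\Sp$. In the group ring, $t_y-1$ therefore lies in the ideal generated by
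the six elements $t_w-1$ with
\[
w\in W=\{u,\;v,\;u+v,\;y+u,\;y+v,\;y+u+v\}.
\]
Consequently
\begin{equation}\label{eq:ideal}
(t_y-1)^{6r}\in\bigl((t_w-1)^r : w\in W\bigr).
\end{equation}

We show by induction on $j=1,\dots,N$ that
\[
(t_y-1)^{6rj}\prod_{i=1}^{N-j}(t_{w_i}-1)^r
\]
annihilates $V$ for every basic tuple $(y,w_1,\dots,w_{N-j})$. For $j=1$ this
follows from the hypothesis, because $\mathrm{GL}_g(\Z)\subset\Sp$ acts
transitively on basic $N$-tuples.

Assume the claim for some $j<N$, and let $(y,w_1,\dots,w_{N-j-1})$ be basic.
Its length is at most $N-1\leq g-2$, so we can extend it by two vectors $u,v$
to a basic tuple. For each $w\in W$ the tuple $(y,w_1,\dots,w_{N-j-1},w)$ is
then basic. The claim for $j$, applied to these six tuples, and
\eqref{eq:ideal} give the claim for $j+1$. The case $j=N$ proves the lemma.
\end{proof}

\begin{cor}\label{cor:symplectic}
Let $L\geq2$ and $g\geq 2k+2$. If $M$ is $n$-unipotent, then $H_k(\Sp(L);M)$ is
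$6n(k+1)(2k+1)$-unipotent.
\end{cor}

\begin{proof}
Combine Proposition \ref{prop:product} and Lemma \ref{lem:polarize}, with
$N=2k+1$ and $r=n(k+1)$.
\end{proof}

\begin{thm}\label{thm:unipotent}
Let $L\geq 2$ and $g\geq 2k+2$, and let $R$ be an abelian group. Then the
$\Sp$-module $H_k(\Mod_g(L);R)$ is $(k+2)^4$-unipotent.
\end{thm}

\begin{proof}
Conjugation by $\Mod_g$ acts on the Hochschild--Serre spectral sequence of
\eqref{eq:extension},
\[
E^2_{i,j}=H_i\bigl(\Sp(L);H_j(\I_g;R)\bigr)\Longrightarrow
H_{i+j}(\Mod_g(L);R).
\]
Let $i+j=k$. Then $j\leq g-2$ and $g\geq 2i+2$. By Corollaries
\ref{cor:torelli} and \ref{cor:symplectic}, the term $E^2_{i,j}$ is
$6(j+1)(i+1)(2i+1)$-unipotent. The theorem follows, because
\[
\sum_{i+j=k}6(j+1)(i+1)(2i+1)=(k+1)^2(k+2)(k+3)\leq (k+2)^4 .\qedhere
\]
\end{proof}

\section{A splitting for $H^*(\Mod_g(Dp^m);\F_p)$}\label{sec:splitting}

Throughout this section we fix a prime $p$, an integer $D\geq1$ prime to $p$,
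and an integer $k\geq 0$ with $g\geq 2k+2$. Cohomology has coefficients in
$\F_p$ unless indicated otherwise, and it is continuous for profinite groups.
We put
\[
c=\lceil 4\log_p(k+2)\rceil,\qquad r=\lceil\log_2(k+1)\rceil .
\]
Thus $p^c\geq(k+2)^4$. In particular $c\geq1$, and $c\geq4$ if $p=2$. The idea
of comparing a level subgroup with its $p$-adic closure follows Calegari's
treatment of $\SL_n$ \cite{calegari}.

Let $G=\Sp_{2g}(\Z_p)$, let $K_m$ be the kernel of $G\to\Sp_{2g}(\Z/p^m)$, and
let $\Gamma_m=\Mod_g(Dp^m)$. By the Chinese remainder theorem,
$\Gamma_m/\Gamma_{m'}\cong K_m/K_{m'}$ for $m'\geq m\geq0$. The group
$\Gamma_0/\Gamma_m$ is generated by the classes of the $t_y$ with $y\in DH$.
These classes are exactly the transvections of $\Sp_{2g}(\Z/p^m)$.

The groups $\Gamma_m$ are of type $FP_\infty$, since $\Mod_g$ has a subgroup of
finite index with a finite classifying space \cite{harer}. So $H^j(\Gamma_m)$
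is finite for all $j$ and $m$.

\begin{defn}
The \emph{completed cohomology} of the tower is the graded ring
\[
\cH^*=\varinjlim_m H^*(\Gamma_m).
\]
It is a smooth representation of $G$, meaning that every vector has an open
stabilizer.
\end{defn}

The colimit over $m'$ of the Hochschild--Serre spectral sequences for
$\Gamma_{m'}\subset\Gamma_m$ is a multiplicative spectral sequence
\begin{equation}\label{eq:emerton}
E_2^{i,j}=H^i(K_m;\cH^j)\Longrightarrow H^{i+j}(\Gamma_m);
\end{equation}
compare \cite{emerton}. Its edge maps are the inflation
$H^*(K_m)\to H^*(\Gamma_m)$ and the canonical map
$\rho_m\colon H^*(\Gamma_m)\to\cH^*$.

For $m\geq c$ the group $K_m$ is a uniform pro-$p$ group. Its Frattini subgroup
is $K_{m+1}$, and $K_m/K_{m+1}\cong\spl_{2g}(\F_p)$. By a theorem of Lazard
\cite{lazard}, see also \cite{sw}, the cohomology of a uniform group is the
exterior algebra on its first cohomology. Hence
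\begin{equation}\label{eq:lazard}
H^*(K_m)\cong\Lambda^*\bigl(\spl_{2g}(\F_p)^\vee\bigr)\qquad(m\geq c).
\end{equation}
Classes of degree one vanish on the Frattini subgroup. It follows that
\begin{equation}\label{eq:null}
H^i(K_m)\longrightarrow H^i(K_{m+1})\ \text{ is zero for $i>0$ and $m\geq c$.}
\end{equation}

\begin{prop}\label{prop:finite}
For $j\leq k$, the group $K_c$ acts trivially on $\cH^j$, and $\cH^j$ is
finite.
\end{prop}

\begin{proof}
For $a\geq 1$, the assignment $1+p^aX\mapsto\omega(X-,-)$ embeds $K_a/K_{a+1}$
into the space of symmetric bilinear forms on $H/p$. It sends $t_y^{p^a}$ to
the form $\omega(y,-)\,\omega(y,-)$. Such forms span the whole space, also for
$p=2$. So for $m\geq c$ the group $K_c/K_m$ is generated by $p^c$-th powers of
transvections.

Let $t$ be a transvection of $\Sp_{2g}(\Z/p^m)$. Theorem \ref{thm:unipotent}
and the inequality $p^c\geq(j+2)^4$ show that $t^{p^c}-1=(t-1)^{p^c}$
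annihilates $H_j(\Gamma_m;\F_p)$. Thus $K_c$ acts trivially on this group, on
its dual, and on $\cH^j$.

Finiteness follows by induction on $j$ from \eqref{eq:emerton} with $m=c$. We
have $E_2^{0,j}=\cH^j$. The finitely many differentials that leave this position
take values in subquotients of groups $H^i(K_c)\otimes\cH^{j'}$ with $j'<j$.
These are finite by induction and \eqref{eq:lazard}. The group
$E_\infty^{0,j}$ is a quotient of $H^j(\Gamma_c)$, so it is finite too.
\end{proof}

The next lemma is responsible for the logarithmic bound on $m$.

\begin{lem}\label{lem:formal}
Let $m\geq c$, and let $B$ be a complex of smooth $\F_p$-representations of
$K_m$. Assume that its cohomology lies in $2^s$ consecutive degrees and
consists of finite trivial representations. Then
\[
B\cong\bigoplus_jH^j(B)[-j]
\]
in the derived category of smooth representations of $K_{m+s}$.
\end{lem}

\begin{proof}
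The case $s=0$ is clear. For $s>0$, cut the range of degrees in half to obtain
a triangle
\[
\tau^{\leq a}B\longrightarrow B\longrightarrow\tau^{>a}B
\xrightarrow{\ \delta\ }(\tau^{\leq a}B)[1].
\]
By induction, both truncations are sums of their shifted cohomology groups over
$K_{m+s-1}$. Over that group, $\delta$ is a matrix with entries in
\[
H^{j-i+1}(K_{m+s-1})\otimes\Hom\bigl(H^j(B),H^i(B)\bigr),\qquad i\leq a<j .
\]
All these entries have positive degree. By \eqref{eq:null}, $\delta$ restricts
to zero on $K_{m+s}$, and the triangle splits there.
\end{proof}

\begin{prop}\label{prop:leray}
Let $m\geq c+r$. Then $\rho_m$ is onto in degrees at most $k$. For any linear
section $\lambda$ of $\rho_m$ in these degrees, the map
\[
H^*(K_m)\otimes\cH^*\longrightarrow H^*(\Gamma_m),\qquad
u\otimes v\longmapsto \mathrm{inf}(u)\cdot\lambda(v),
\]
is bijective in degrees at most $k$.
\end{prop}

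\begin{proof}
Choose a resolution $F_*\to\Z$ by finitely generated free $\Z\Gamma_0$-modules.
Let $\mathcal O$ be the space of locally constant functions $G\to\F_p$. We let
$\Gamma_0$ act on it by left translation and $G$ by right translation. Put
\[
C=\Hom_{\Gamma_0}(F_*,\mathcal O).
\]
This is a complex of smooth $G$-representations whose terms are injective over
every $K_m$. So $C^{K_m}$ computes the hypercohomology of $K_m$ with
coefficients in $C$. By Shapiro's lemma it also computes $H^*(\Gamma_m)$.
Moreover $H^*(C)=\cH^*$, and the inclusion $C^{K_m}\subset C$ induces $\rho_m$.

By Proposition \ref{prop:finite}, Lemma \ref{lem:formal} applies to
$B=\tau^{\leq k}C$, viewed over $K_c$, with $s=r$. Hence over $K_m$ the complex
$B$ is a sum of shifted trivial representations. The map
$H^j(K_m;B)\to H^j(B)=\cH^j$ is therefore onto for $j\leq k$. It factors
through $H^j(K_m;C)=H^j(\Gamma_m)$, so $\rho_m$ is onto in these degrees.

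In \eqref{eq:emerton} we have $E_2^{i,j}=H^i(K_m)\otimes\cH^j$ for $j\leq k$.
We have just seen that $E_2^{0,j}$ consists of permanent cycles for $j\leq k$.
By multiplicativity, no differential leaves the rows $j\leq k$. Hence
$E_2=E_\infty$ in total degrees at most $k$. The map in the statement respects
the filtrations and induces this identification on associated graded groups.
\end{proof}

\begin{cor}\label{cor:factor}
Let $m\geq c+r$ and $j\leq k$. Then the restriction map
$H^j(\Gamma_m)\to H^j(\Gamma_{m+1})$ has the same kernel as $\rho_m$.
\end{cor}

\begin{proof}
Use the decomposition of Proposition \ref{prop:leray}. By \eqref{eq:null}, the
part $H^{>0}(K_m)\otimes\cH^*$ restricts to zero on $\Gamma_{m+1}$. On the
complementary part $1\otimes\cH^*$ the map $\rho_m$ is injective. Since
$\rho_m$ factors through the restriction map, both kernels equal the first
part.
\end{proof}

We can now prove the splitting theorem.

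\begin{thm}\label{thm:main}
Let $p$ be a prime, let $D$ be prime to $p$, and assume that
\[
g\geq 2k+2,\qquad m\geq\lceil 4\log_p(k+2)\rceil+\lceil\log_2(k+1)\rceil+1 .
\]
Then $\cH^j$ is finite for $j\leq k$, and in degrees at most $k$ there is a
canonical isomorphism
\[
\Lambda^*\bigl(\spl_{2g}(\F_p)^\vee\bigr)\otimes\cH^*
\xrightarrow{\ \cong\ }H^*(\Mod_g(Dp^m);\F_p).
\]
It is multiplicative and $\Sp_{2g}(\Z/p^m)$-equivariant. Under these
isomorphisms, restriction from level $Dp^m$ to level $Dp^{m+1}$ is the
augmentation on the first factor and the identity on the second.
\end{thm}

\begin{proof}
Finiteness is Proposition \ref{prop:finite}. Let $R_m^*\subset H^*(\Gamma_m)$ be
the image of $H^*(\Gamma_{m-1})$. This is a $G$-stable subring. Since
$m-1\geq c+r$, Proposition \ref{prop:leray} and Corollary \ref{cor:factor} show
that $\rho_m$ maps $R_m^*$ isomorphically onto $\cH^*$ in degrees at most $k$.
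The inverse is a canonical section $\lambda$ of $\rho_m$, and it is
multiplicative and equivariant. Apply Proposition \ref{prop:leray} to this
section and use \eqref{eq:lazard}.

For the last statement, restriction maps $R_m^*$ into $R_{m+1}^*$, compatibly
with the maps to $\cH^*$. It annihilates $H^{>0}(K_m)$ by \eqref{eq:null}.
\end{proof}

\section{Applications}\label{sec:appl}

We keep the notation of Section \ref{sec:splitting}. In particular
$g\geq 2k+2$.

\subsection{Betti numbers of moduli spaces}\label{subsec:betti}

The Lie algebra $\spl_{2g}$ has dimension $2g^2+g$, so Theorem \ref{thm:main}
gives the following formula.

\begin{cor}\label{cor:betti}
For $m\geq c+r+1$, the $k$-th mod $p$ Betti number of the moduli space of genus
$g$ curves with level $Dp^m$ structure is
\[
\sum_{i=0}^k\binom{2g^2+g}{i}\dim\cH^{k-i}.
\]
In particular it does not depend on $m$.
\end{cor}

Some restriction on the degree is necessary. The Euler characteristic of
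$\Mod_g$ is not zero \cite{hz}, so the sum of all Betti numbers of $\Gamma_m$
grows at least linearly in the index.

For $p$ odd and $D=1$, Sato \cite{sato} shows that $H_1(\Gamma_m;\Z)$ is a free
$\Z/p^m$-module of rank $(4g^3-g)/3$ when $g\geq3$. Corollary \ref{cor:betti}
then gives
\[
\dim\cH^1=\binom{2g}{3}-2g \qquad (g\geq4).
\]
So the completed cohomology grows with the genus, in contrast with the case of
$\SL_n(\Z)$ in \cite{ce}.

\subsection{Growth of torsion}\label{subsec:torsion}

\begin{thm}\label{thm:torsion}
There is a constant $\kappa$, depending on $g$, $k$, $p$ and $D$, such that for
all $m\geq1$
\[
\bigl|H_k(\Mod_g(Dp^m);\Z)_{\mathrm{tors}}\bigr|\leq p^{\kappa m}.
\]
\end{thm}

\begin{proof}
Put $V=H_k(\Gamma_m;\Z)$, $q=p^m$, $n=(k+2)^4$ and $Q=\Gamma_0/\Gamma_m$. Let
$t\in Q$ be a transvection, and let $x$ be the endomorphism $t-1$ of $V$. From
$t^q=1$ we get $qx\in x^2\Z[x]$, and hence $q^{n-1}x\in x^n\Z[x]$. This is zero
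by Theorem \ref{thm:unipotent}. Since transvections generate $Q$, the group $Q$
acts trivially on $q^{n-1}V$.

In particular $Q$ acts trivially on $V[1/p]$. As $\Gamma_1/\Gamma_m$ is a
$p$-group, it follows that $V[1/p]\cong H_k(\Gamma_1;\Z[1/p])$. So the torsion
of order prime to $p$ does not depend on $m$.

Let $e$ be the exponent of the torsion subgroup of $H_k(\Gamma_0;\Z)$, and let
$v\in V$ be a torsion element. Then $eq^{n-1}v$ is $Q$-invariant and maps to
zero in $H_k(\Gamma_0;\Z)$. Composing that map with the transfer gives the norm
of $Q$, so
\[
|Q|\,e\,q^{n-1}v=0 .
\]
We have $|Q|\leq q^{2g^2+g}$. Hence the exponent of the torsion subgroup of $V$
is at most $e\,q^{2g^2+g+n}$. The number of generators of its $p$-part is at
most $\dim H_k(\Gamma_m;\F_p)$, which is bounded in $m$ by Corollary
\ref{cor:betti}. These two bounds prove the theorem.
\end{proof}

Sato's computation shows that a bound of this shape is optimal already for
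$k=1$.

\begin{rem}
A unipotent automorphism of finite order of a rational vector space is the
identity. So Theorem \ref{thm:unipotent} and the transfer give
$H_k(\Mod_g(L);\Q)\cong H_k(\Mod_g;\Q)$ for all $L$ and $g\geq2k+2$. This is
the closed case of Putman's theorem \cite{putman-level}, in a linear range. We
make no claim of novelty here, since a linear range can also be deduced from
the rational results of \cite{gaifullin} and Borel's stability theorem.
\end{rem}

\subsection{The ring $\cH^*$ and small levels}\label{subsec:open}

We end with two problems that remain open. Theorem \ref{thm:main} reduces the
stable mod $p$ cohomology at all deep levels to the finite groups $\cH^j$, but
it does not compute them. By Corollary \ref{cor:torelli} and the proof of
Proposition \ref{prop:finite}, the $p^c$-th power of every transvection acts
trivially on $H^j(\I_g)$ for $j\leq k$. One can hope to approach $\cH^*$ from
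the Torelli group through \eqref{eq:extension}, but this requires knowledge of
the $p$-torsion in its homology.

Second, our bound on $m$ grows logarithmically with $k$. We do not know whether
a single value of $m$ works in all degrees of the stable range.

\end{document}
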